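\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\dalt}{dalt}

\begin{document}

\title{On the Turaev genus of satellites and connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Turaev genus measures how far a knot is from being alternating. We show that there is a universal constant $N$ with two properties. The Turaev genus of a satellite knot of wrapping number at least two is at least $1/N$ times the crossing number of its companion. The Turaev genus of a connected sum is at least $1/N$ times the sum of the Turaev genera of the summands. Both statements also hold for the dealternating number. The proofs use no knot homology. They show that the alternating part of a diagram, however large, contributes only an $I$-bundle and alternating summands to the complement of a companion torus or decomposing sphere, apart from a controlled number of alternating tangles.
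\end{abstract}

\maketitle

\section{Introduction}

A knot diagram $D$ with $c(D)$ crossings determines a closed orientable surface, its Turaev surface (cf.\ \cite{Tu}, \cite{DFKLS}). The genus of this surface is
$$g_T(D)=\tfrac12\bigl(2+c(D)-s_A(D)-s_B(D)\bigr),$$
where $s_A$ and $s_B$ count the circles in the all-$A$ and all-$B$ states. The Turaev genus $g_T(K)$ of a knot $K\subset S^3$ is the minimum over all diagrams. It vanishes exactly for alternating knots, and it is at most half the crossing number $c(K)$.

The difficulty lies in bounding $g_T$ from below. Lowrance proved that the width of knot Floer homology satisfies $w_{HF}(K)\le g_T(K)+1$ (cf.\ \cite{Lo}). Similar bounds come from Khovanov homology \cite{CKS}, concordance invariants \cite{DL}, \cite{JKK}, and spanning surfaces \cite{It}. These bounds say little about how $g_T$ itself behaves under the two basic operations on knots. We treat both operations, with no hypothesis on the knots involved. Recall that the \emph{wrapping number} of a knot in a solid torus is the least number of points in which it meets a meridian disk.

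\begin{theorem}\label{sat}
There is a universal constant $N$ such that, if a knot $K$ has wrapping number at least two in a solid torus whose core is a nontrivial knot $C$, then
$$g_T(K)\ge c(C)/N .$$
\end{theorem}

\begin{theorem}\label{sum}
There is a universal constant $N$ such that, for all $n$ and all knots $K_1,\dots,K_n$,
$$\frac1N\sum_{i=1}^n g_T(K_i)\le g_T(K_1\#\cdots\#K_n)\le\sum_{i=1}^n g_T(K_i).$$
\end{theorem}

Menasco showed that a prime alternating knot is not a satellite \cite{Me}, and work of Adams gives the same conclusion for Turaev genus one (cf.\ \cite{Ad}, \cite{Lo2}). Theorem \ref{sat} is a counterpart of these results in every genus: only finitely many knots are companions, with wrapping number at least two, of knots of a given Turaev genus. For each fixed pattern the theorem determines $g_T(K)$ up to a constant factor.

Lackenby proved that $c(K)\ge c(C)/10^{13}$ for every satellite $K$ of $C$ (cf.\ \cite{La2}, see also \cite{Ke}). We use his theorem, and Theorem \ref{sat} strengthens it, apart from the constant, when the wrapping number is at least two. The crossing number on the left is replaced by an invariant that ignores alternating regions of any size.

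Whether $g_T$ is additive is a standard question (cf.\ \cite{CK}, \cite{KK}). Additivity holds for adequate knots \cite{Ab} and for a family studied in \cite{JKK}. For general knots we know of no earlier lower bound for $g_T(K_1\#K_2)$ that tends to infinity with $g_T(K_1)$. Theorem \ref{sum} gives additivity up to a constant factor, as Lackenby did for the crossing number \cite{La1}. Its upper bound is elementary. We do not address exact additivity, and we make no attempt to estimate $N$.

The proofs start from Menasco's standard position for a surface. A quantitative form of his innermost curve argument shows that the complement of the surface is an $I$-bundle away from a few places. These places may be joined by very long strips, and the key step is that the relevant strips cross each other only a few times. The plan of drawing a new diagram in the complement of an $I$-bundle is Lackenby's \cite{La1}, \cite{La2}.

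Section \ref{marksec} compares the Turaev genus with a count of marked edges. Section \ref{surfsec} studies surfaces in standard position, and Section \ref{cutsec} describes their complements. Section \ref{mainsec} proves the two theorems and gives an example. Section \ref{daltsec} treats the dealternating number. Throughout, $O(x)$ denotes a quantity at most a universal constant times $x$. A \emph{puncture} of a surface is a point where the knot crosses it. Prime knots are nontrivial, and prime factors are regarded as unoriented.

\section{Turaev Genus and Marked Diagrams}\label{marksec}

\subsection{Blocks and Chains}

Each end of an edge of a diagram is an over end or an under end. The edge is \emph{alternating} if it has one of each. A \emph{state circle} is a circle of the all-$A$ or all-$B$ state. Along alternating edges a state circle follows the boundary of one face. At a non-alternating edge it switches to the face on the other side.

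Cut some edges of a diagram. A resulting component $t$ is a \emph{block} if it has a crossing and its uncut edges are alternating. Suppose $t$ has $c(t)$ crossings and $d(t)$ loose ends, contains $s(t)$ state circles, and has $b(t)$ complementary regions containing loose ends. Its state circles correspond to its other complementary regions, so Euler's formula gives
\begin{equation}\label{block}
c(t)-s(t)=\tfrac12 d(t)-2+b(t).
\end{equation}
If a block lies in a disk with its loose ends on the boundary, then over and under ends alternate around the disk.

A \emph{chain} is a horizontal tangle sum $t=t_1+\dots+t_k$ of blocks with four ends each. The two edges between neighboring summands are both alternating or both non-alternating, and in the first case we may merge the summands. After merging, each $t_i$ connects left to right in one state and top to bottom in the other, and its neighbors behave oppositely. So each summand with two neighbors carries a state circle that turns back in both neighbors. With \eqref{block} this gives $c(t)-s(t)\le2$. The same count shows that the numerator closure satisfies $g_T(\num(t))\le1$.

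\begin{definition}
A \emph{marked diagram} is a knot diagram with some disjoint disks, called \emph{boxes}, each containing a chain, and some points on edges outside the boxes, called \emph{marks}. Every edge that leaves a box must carry a mark, and so must every non-alternating edge not contained in a box.
\end{definition}

\begin{lemma}\label{upper}
A marked diagram $D$ with $e$ marks has $g_T(D)\le 3e$.
\end{lemma}
\begin{proof}
If $e=0$, then $D$ is alternating. Otherwise cut at the marks. Each component $t$ is an arc, a block or a chain, and has $c(t)-s(t)\le\frac32d(t)$. Summing gives $2g_T(D)-2\le3e$.
\end{proof}

\subsection{Marking a Diagram}

A diagram is \emph{prime} if no circle meets it in two points and has crossings on both sides. The next lemma uses Thistlethwaite's decomposition into alternating tangles \cite{Th}. It is a linear version of a finiteness theorem of Armond and Lowrance (cf.\ \cite{AL}, see also \cite{Ki}).

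\begin{lemma}\label{chains}
A prime diagram $D$ with $g_T(D)=g\ge1$ can be marked with $O(g)$ marks.
\end{lemma}
\begin{proof}
Cut all non-alternating edges. Let $G$ be the plane graph whose vertices are the resulting blocks and whose edges are the non-alternating edges. The checkerboard sign of a crossing changes exactly along non-alternating edges, so $G$ is bipartite. Since $D$ is prime, each edge cut of $G$ has even size at least four. In particular $d(t)\ge4$, and $b(t)=1$ when $d(t)=4$.

For a state circle $\gamma$ not contained in a block, let $d(\gamma)$ be the number of edges of $G$ on it. This number is even, by the checkerboard coloring. It is not $2$, since then two faces would share two edges and $D$ would not be prime. The sums $\sum d(t)$ and $\sum d(\gamma)$ both equal twice the number of edges of $G$. Hence \eqref{block} gives
$$2g-2\ge\sum_t\Bigl(\frac{d(t)}4-1\Bigr)+\sum_\gamma\Bigl(\frac{d(\gamma)}4-1\Bigr).$$
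So those $d(t)$ and $d(\gamma)$ that exceed four have sum at most $24g$. Therefore all but $O(g)$ edges $\varepsilon$ of $G$ have the following property: both state circles through $\varepsilon$ have $d=4$, and the $A$-circle visits only vertices of degree four.

Call an edge \emph{doubled} if its endpoints have degree four and are joined by a second edge. We claim that such an $\varepsilon$ is doubled. Let its $A$-circle visit $v_1,v_2,v_3,v_4$, with $\varepsilon=v_1v_2$. The claim is clear if $v_1=v_3$ or $v_2=v_4$. Otherwise these vertices form an embedded cycle that turns alternately left and right. The other edges at $v_1$ and $v_3$ lie on one side of the cycle, and those at $v_2$ and $v_4$ lie on the other side. The $B$-circle through $\varepsilon$ visits $w,v_1,v_2,w'$, leaving the cycle at both $v_1$ and $v_2$. Since $G$ is bipartite, $w$ and $w'$ lie strictly on opposite sides of the cycle. But they are adjacent, which is a contradiction.

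Two vertices of degree four are joined by at most two edges, unless $G$ has just four edges. So we may assume that the doubled edges form disjoint doubled paths, or that $G$ is a doubled cycle. In the latter case omit one vertex to obtain a doubled path. Exactly four edges leave each of these paths and each of their subpaths. The complement of such a subpath is connected, so a circle meeting $D$ in four points encloses it. Thus each path is a chain. Put each in a box, and mark the $O(g)$ edges of $G$ not contained in boxes.
\end{proof}

\subsection{Incompressible Boxes}

Thicken each box to a ball, and call its boundary a \emph{box sphere}. A two-string tangle is \emph{prime} if it has no local knots and is not rational. Its boundary is then incompressible. Lickorish \cite{Li} proved that a tangle is prime exactly when its double branched cover is irreducible and boundary irreducible, and that a knot which is the union of two prime tangles is prime. Menasco \cite{Me} proved that connected alternating diagrams give non-split links, and that prime reduced alternating diagrams give prime links. In particular, the prime factors of an alternating knot are alternating.

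Let $t_i$ be a summand of a chain in a prime knot diagram. It is not the vertical tangle $\infty$, because both of its closures are non-split. It also has no local knots. Indeed, substituting $t_i$ for a crossing of the Borromean rings gives a prime alternating diagram of a link with more than one component.

A sum of such tangles, at least two of them non-integral, is prime. To see this, discard the integral summands, which does not change the homeomorphism type. The double branched cover is then a union of irreducible manifolds along incompressible, boundary incompressible annuli, and the usual innermost disk argument applies.

Call a chain \emph{long} if its summands have no local knots, none is $\infty$, and at least four are non-integral. Let $t$ be long and $\rho$ rational, with $\num(t+\rho)$ a knot. If $\rho\ne\infty$, this knot is a union of two prime tangles, so it is prime, and it has $g_T\le1$. If $\rho=\infty$, it is a connected sum of alternating knots.

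\begin{proposition}\label{reduce}
Let $g_T(K)=g$. The prime factors of $K$ can be divided into three lists:
\begin{enumerate}
\item alternating knots,
\item $O(g)$ knots of Turaev genus one, and
\item the prime factors of a knot $K_0$ having a marked diagram with $O(g)$ marks, in which every boxed chain is long and every box sphere is incompressible in the complement of $K_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write a diagram of Turaev genus $g$ as a connected sum of prime diagrams. Their genera add up to $g$. Those of genus zero contribute to the first list. Mark the others by Lemma \ref{chains} and form their connected sum along marked edges, marking the new edges. If a chain is not long, combine consecutive integral summands to rewrite it as a sum of at most seven alternating tangles. Then replace its box by at most twelve new marks.

Now suppose the sphere around a long chain $t$ is compressible. It compresses to the outside, so the outside tangle is a rational tangle $\rho$ with local knots. Thus $\num(t+\rho)$ is a connected summand, and we move its factors to the first two lists. Replace $t$ by an alternating diagram of a rational tangle $t'$ with $\num(t'+\rho)$ trivial, and erase the box. No new marks are needed. This step can occur only $O(g)$ times.
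\end{proof}

\section{Surfaces in Standard Position}\label{surfsec}

\subsection{Systems of Tori and Spheres}

Let $X\subset S^3-K$ be the exterior of a nontrivial knot. Call $X$ \emph{tight} if $K$ has wrapping number at least two in the solid torus $\overline{S^3-X}$. A \emph{torus system} is the boundary of a nonempty disjoint union of tight exteriors of prime knots.

A \emph{piece} is a connected submanifold $W\subset S^3$ bounded by spheres, together with a proper $1$-manifold $k\subset W$ that meets each boundary sphere in zero or two points. Joining each pair of points by an arc on its sphere gives \emph{the knot of the piece}. Fix non-alternating prime knots $K_1,\dots,K_n$. A \emph{sphere system} for them is a disjoint union of twice-punctured spheres cutting $(S^3,K)$ into pieces, among which are distinct pieces $W_1,\dots,W_n$ with knots $K_1,\dots,K_n$. The other pieces are \emph{extra}.

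Let $\Sigma$ be a system of either kind, and let $\Delta$ be a disk with $\Delta\cap\Sigma=\partial\Delta$. We use two facts, in both of which the parity of intersections with $K$ determines the type of $\partial\Delta$.
\begin{enumerate}
\item[(S0)] If $\Delta$ misses $K$, then $\partial\Delta$ bounds an unpunctured disk in $\Sigma$. Surgery along $\Delta$, followed by deleting the unpunctured sphere, gives an isotopic system.
\item[(S1)] If $\Delta$ meets $K$ once, then $\Sigma$ is a sphere system, and surgery along $\Delta$ gives another sphere system. Indeed, the surgery splits the knot of one piece as a connected sum and preserves the others, and the $K_i$ are prime.
\end{enumerate}

Fix a marked diagram $D$ of $K$ with $e$ marks. Write $S^3$ minus two poles as $S^2\times\mathbb R$, with height $z$ and with $D$ at height zero. At each crossing outside the boxes, the vertical segment between the strands is the \emph{crossing arc}. In each face with at least two marks, join cyclically consecutive marks by arcs called \emph{chords}. We take these to have disjoint interiors and to miss the boxes. There are at most $2e$ chords. The \emph{weight} of a system is its number of intersections with the crossing arcs and chords.

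Suppose some system lies outside the boxes. Among all such systems, isotopic to the given one in the case of tori, choose $\Sigma$ of least weight and then with fewest components. We assume $\Sigma\neq\emptyset$. As in \cite{Me}, $\Sigma$ meets a small ball around each crossing arc in a stack of saddles. By (S0) we may compress $\Sigma$ until it meets the balls above and below the diagram in disks, the \emph{top} and \emph{bottom disks}. We then call $\Sigma$ \emph{standard}. The boundaries of these disks project to the \emph{top} and \emph{bottom curves} in $S^2$. Let $m$ be the number of punctures of $\Sigma$.

We use the following picture of a crossing with $s\ge1$ saddles. It occupies the square $|x|+|y|\le1$, with the overstrand on the $y$-axis and the understrand on the $x$-axis. For some $0<a_1<\dots<a_s<1$, the $j$th saddle from the top projects to the rectangle $|x|\le a_j$, $|y|\le1-a_j$. Its edges $x=\pm a_j$ belong to top curves and its other two edges belong to bottom curves. Its corners are called \emph{feet}. Outside these squares the top and bottom curves coincide.

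\begin{lemma}\label{taut}
Let $\Sigma$ be standard.
\begin{enumerate}
\item No top or bottom curve passes twice through a square or crosses a chord twice.
\item No face contains a disk bounded by an arc of $\Sigma$ from a foot to a puncture, an unmarked arc of $K$ from the puncture to a vertex of the square, and a segment of the square from that vertex to the foot, containing no other foot, provided the interior of the disk misses $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{(1)} The top curves are dual to a tree. So if an arc crosses some top curve twice, it crosses some top curve twice in succession. The subarc between these two points and an arc in the top disk bound a disk $\Delta$ above the diagram, with interior disjoint from $\Sigma$. Apply this to a chord or to the diagonal $y=0$.

For a chord, an isotopy across $\Delta$ lowers the weight by two. If the two points lie on adjacent saddles, extend $\Delta$ between the saddles to the crossing arc, and again the weight drops by two. Otherwise both points lie on the top saddle. Then $\Delta$ extends to a once-punctured disk with boundary on $\Sigma$ that contains the top segment of the crossing arc. By (S1), surgery along it gives a system of smaller weight. Bottom curves are treated in the same way.

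\textbf{(2)} By (1), no chord meets such a disk. Extend the disk to the crossing arc. An isotopy across it slides the puncture past the end of the crossing arc and lowers the weight by one.
\end{proof}

\subsection{Cells and Their Indices}

From each square remove the four corner triangles $|y|>1-a_1$ and $|x|>a_s$. What remains is an \emph{octagon}, which is degenerate when $s=1$. The feet divide its boundary into \emph{gates}. The overstrand crosses two \emph{over gates}, the understrand crosses two \emph{under gates}, and the other gates are \emph{plain}. The top curves cut the octagon into \emph{top strips}, each joining two over gates or two plain gates. Likewise each \emph{bottom strip} joins two under gates or two plain gates. By Lemma \ref{taut}, the two long edges of a strip lie on different curves.

Remove the octagons from $S^2$ and cut along $\Sigma$. The resulting surfaces are the \emph{cells}. Crossings without saddles lie inside cells. The boundary of a cell consists of gates and of arcs or circles of $\Sigma$, called its \emph{sides}. A \emph{top region} is a component of $S^2$ cut along the top curves. It consists of cells joined by top strips. \emph{Bottom regions} are defined similarly.

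If a cell $p$ has $\sigma$ plain gates, $o$ over gates and $u$ under gates, put
$$\iota_+(p)=\sigma+o-2\chi(p),\qquad\iota_-(p)=\sigma+u-2\chi(p).$$
The Euler characteristics of the top regions add up to $2$, as do those of the bottom regions. Hence
\begin{equation}\label{index}
\sum_p\iota_+(p)=\sum_p\iota_-(p)=-4 .
\end{equation}
A cell is \emph{clean} if it contains no mark or box. At most $2e$ cells are not clean. A cell is \emph{regular} if it is clean, has no punctures, and has $\iota_+=\iota_-=0$. All other cells are \emph{special}.

\begin{lemma}\label{cells}
A regular cell is a disk with $(\sigma,o,u)$ equal to $(2,0,0)$, $(1,1,1)$ or $(0,2,2)$. The total number of special cells, their gates and their sides is $O(e+m)$.
\end{lemma}
\begin{proof}
Let $p$ be clean and without punctures. Every edge of $D$ that meets $p$ is alternating, so counting over and under ends gives $o=u$. Each boundary circle of $p$ has a gate, since otherwise its top and bottom disks would form an unpunctured sphere. If $p$ were a disk with $\sigma+o=1$, both long edges of the top strip attached to it would lie on one curve. So $\iota_+(p)=\iota_-(p)\ge0$, with equality only in the three listed cases.

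Every cell has $\iota_++\iota_-\ge-4$, so \eqref{index} shows that there are $O(e+m)$ special cells. A cell with $b$ boundary circles satisfies $2\sigma+o+u+4b=\iota_++\iota_-+8$. Summing over the special cells finishes the proof.
\end{proof}

\subsection{Valleys}

A \emph{top band} is a component of the union of the top strips and the regular cells. It is an annulus, or a rectangle whose short edges are gates of special cells. Its two long edges lie on different top curves.

Fix a point in a special cell, and define the \emph{inside} of a top or bottom curve to be the complementary disk not containing this point. A top band is a \emph{top valley} if it lies outside both of its curves. Every other top band lies inside exactly one of them. An annular band is an entire top region not containing the chosen point, so valleys are rectangles. Bottom bands and valleys are defined in the same way. By Lemma \ref{cells} there are $O(e+m)$ valleys. A \emph{core} of a valley is an arc in it joining its short edges.

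There is no bound on the length of a valley. Nevertheless the following holds.

\begin{lemma}\label{valley}
The cores can be chosen so that the top cores cross the bottom cores $O(e+m)$ times in total.
\end{lemma}
\begin{proof}
Suppose an arc never crosses the same top curve twice in succession. Once it has entered the inside of a top curve, it can only go on entering. So it crosses a top valley from one long edge to the other at most once in all. The same holds for bottom curves and valleys.

Orient each edge of each square from the understrand toward the overstrand. This gives a normal direction to $\Sigma\cap S^2$ at each foot. Call a side of a regular cell a \emph{fold} if the directions at its two feet both point into the cell or both point out of it. Along the boundary of a face, two squares joined by an alternating edge are both oriented clockwise or both counterclockwise. A fold joins feet of opposite kinds. So marks separate its ends along the boundary of the face, and it crosses a chord.

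Let $p$ be a regular cell that has a fold and lies in a bottom valley. A chord enters $p$ and must leave through a side. By Lemma \ref{taut} it leaves through a different bottom curve, so it crosses the valley. By the first paragraph each chord does this at most once. Hence there are at most $2e$ such cells.

Let $\gamma$ be the core of a bottom valley, drawn straight across each of its strips. Within one strip, $\gamma$ crosses at least two top curves, all distinct. When $\gamma$ leaves a regular cell $p$ through a gate, the first top curve it meets passes through each foot of that gate at which the direction points out of $p$. A plain gate has one such foot and an under gate has two.

Suppose $p$ has no fold. We check that the top curves met just before and just after $p$ are the two different long edges of the top band through $p$.
\begin{itemize}
\item In type $(2,0,0)$, each of the two sides has exactly one outward foot.
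\item In type $(1,1,1)$, the side joining the under gate to the plain gate ends at the inward foot of the plain gate. So the outward foot of the plain gate is on the other long edge.
\item In type $(0,2,2)$, no side joins the two under gates, so they lie on different long edges.
\end{itemize}

Thus $\gamma$ crosses a top curve twice in succession only at cells with folds. If it passes through $f$ such cells, the first paragraph shows that it meets the top valleys in at most $2f+3$ arcs. These are $f$ at the folds, $f+1$ between them, and two at the ends. Over all bottom valleys this gives $O(e+m)$ disjoint arcs. Each top valley is a disk, so it has a core crossing each of these arcs at most once.
\end{proof}

\section{Cutting Along the Surface}\label{cutsec}

\subsection{A Graph with Few Crossings}

We need one remark on small tangles. Suppose that a disk meets a knot diagram in a tangle with two \emph{upper} and two \emph{lower} endpoints. Suppose also that every edge of the tangle is alternating when these endpoints are counted as over and under ends. Join the upper endpoints above the disk and the lower ones below it.
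\begin{equation}\label{hook}
\text{If the result is a knot, then it is alternating.}
\end{equation}
Indeed, if the tangle diagram is connected, the two kinds of endpoint alternate around the disk, and the closure is an alternating diagram with one new crossing. Otherwise the tangle consists of two alternating one-string tangles, and the closure is the connected sum of their closures.

Let $\Sigma$ be standard. Choose $h$ so that $\Sigma$ lies in $|z|<h$, and let $M$ be $S^2\times[-h,h]$ cut along $\Sigma$. For an $I$-bundle, the \emph{horizontal boundary} is the $\partial I$-bundle, and a subset is \emph{vertical} if it is a union of fibers.

\begin{proposition}\label{structure}
There is a decomposition $M=H\cup\B\cup\A$, with $H\cap\A=\emptyset$ and with the special cells contained in $H$, that has the following properties.
\begin{enumerate}
\item $\B$ is an $I$-bundle over a compact surface, with horizontal boundary in $\partial M$. Its frontier consists of vertical annuli missing $K$ and vertical rectangles meeting $K$ twice. The rest of its vertical boundary lies in $\partial M$, and $K\cap\B$ is parallel to the core of this part.
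\item $\A$ is a union of balls whose frontiers consist of rectangles. In each frontier rectangle of $\B$, join the two punctures by a \emph{closing arc}. Any knot so obtained from a ball of $\A$ is alternating.
\item There is a graph $\Theta_0\subset\partial H$ containing the punctures of $\Sigma$, the boundary of the frontier of $H$, and one fiber of each frontier annulus, and otherwise missing the frontier. Each component of $(H\cap\partial M)-\Theta_0$ lies in an unpunctured disk of $\Sigma$ or in $S^2\times\{\pm h\}$.
\item Let $\Theta$ be the union of $\Theta_0$, $K\cap H$ and the closing arcs in $\partial H$, pushed slightly into $M$. Then $\Theta$ has a diagram consisting of the parts of $D$ in the special cells, together with $O(e+m)$ crossings outside those parts.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $K$ and the saddles lie in $|z|\le\frac14$. A family of disks in a ball is determined by its boundary. So we may also assume that the top disk over a curve $\beta$ consists of an upright wall over $\beta$ and a level \emph{ceiling} over the inside of $\beta$. Ceilings have height greater than $1$, and inner curves have lower ceilings. We count $S^2\times\{h\}$ as a ceiling too. Arrange the bottom disks symmetrically, with \emph{floors}.

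Let $H$ be the union of the following prisms. Over each special cell take the prism from the floor below it to the ceiling above it. Over each top valley take the prism from height $1$ to the ceiling above it. Under each bottom valley take the prism from height $-1$ to the floor below it. Let $\A$ be the union of the balls $p\times[-\frac12,\frac12]$ for the regular cells $p$ that meet $K$.

The remainder $\B$ is a union of products $D^2\times I$ of four kinds.
\begin{enumerate}
\item[(a)] The space over an octagon, with $|z|\le1$, between two adjacent saddles and their walls.
\item[(b)] The space over the central top strip of an octagon, from the top saddle to height $1$, with fibers running across the strip. There is a bottom counterpart.
\item[(c)] A component of $(p\times[-1,1])-\A$ for a regular cell $p$, with fibers running across the top or bottom band.
\item[(d)] For a top curve $\beta$, the space between its ceiling and the next ceiling above. To this we add the prisms, from height $1$ to that next ceiling, over the non-valley top bands that border $\beta$ from outside. There is a bottom counterpart.
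\end{enumerate}
Each non-valley band is used exactly once in (d), and there the fibers bend around the rim of the ceiling of $\beta$. In all four kinds the fibers end on $\partial M$. The products meet each other, $H$ and $\A$ in unions of fibers. Only in kind (b) does a product meet $K$ or have vertical boundary in $\partial M$. That part of its vertical boundary is the saddle, and the strand of $K$ is parallel to its core. This proves (1).

The ball of $\A$ over a cell of type $(1,1,1)$ has one frontier rectangle and contains an alternating one-string tangle. Over a cell of type $(0,2,2)$ it has two frontier rectangles, one passing over the cell and one under it, and \eqref{hook} applies. This proves (2).

Let $\Theta_0$ consist of the boundary of the frontier of $H$, the sides of the special cells at height zero, and one fiber of each frontier annulus. Choose that fiber to be upright or to lie over a gate. The sides separate the top disks from the bottom disks in $H\cap\Sigma$, which gives (3).

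Draw each closing arc next to the boundary of its rectangle. Then $\Theta-K$ projects to the boundaries of the special cells and of the valleys, up to a small perturbation. It consists of level and upright arcs, with boundedly many over each gate, side, foot and long edge of a valley.

The prisms over the top valleys lie in $z\ge1$, and those under the bottom valleys lie in $z\le-1$. So independent level-preserving isotopies narrow them, away from their ends, to neighborhoods of the cores in Lemma \ref{valley}. Now $\Theta-K$ projects to a plane graph of bounded degree. Counting the punctures and the points where $K$ crosses gates as vertices, this graph has $O(e+m)$ vertices, by Lemmas \ref{cells} and \ref{valley}. Spread the level arcs over each edge into parallel arcs. This creates boundedly many crossings near each vertex and no others, which proves (4).
\end{proof}

\subsection{$I$-bundles in a Knot Exterior}

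The following lemma plays the role of the annular simplifications of \cite{La1}.

\begin{lemma}\label{core}
Let $E$ be the exterior of a prime knot with finitely many open balls removed, and let $T$ be its boundary torus. Let $\B\subset E$ be an $I$-bundle over a compact surface that meets $\partial E$ exactly in its horizontal boundary. Suppose that no boundary curve of a frontier annulus of $\B$ is an essential non-meridional curve on $T$.

Then one can cut off disjoint boundary parallel regions, along meridional frontier annuli, to obtain $E'\subset E$ such that every component of $\B$ in $E'$ has trivial image in $\pi_1(E)$.
\end{lemma}
\begin{proof}
A frontier annulus $F$ whose core is not null-homotopic has meridional boundary on $T$. Since the knot is prime, $F$ is parallel into $T$ across a solid torus $V_F$, once the balls are filled in. Any two of these solid tori are nested or disjoint. Otherwise the complement of one, which carries $\pi_1(E)$, would lie in the other. Remove the maximal $V_F$ to obtain $E'$.

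Every frontier annulus in the interior of $E'$ has null-homotopic core. Cut $E'$ along these annuli. By van Kampen's theorem, $\pi_1(E')=\pi_1(E)$ is the free product of a free group and the images of the fundamental groups of the resulting parts. A knot group is freely indecomposable, so each image is trivial or the whole group.

A horizontal boundary component of a component of $\B$ carries a subgroup of index at most two. This subgroup has abelian image, since the surface lies in $\partial E$. The group of a nontrivial knot is not virtually abelian, so each component of $\B$ in $E'$ has trivial image.
\end{proof}

The boundary torus $T'$ of $E'$ is isotopic to $T$, once the balls are filled in. It is made of meridional frontier annuli and parts of $T$.

\section{Connected Sums and Satellites}\label{mainsec}

\subsection{Connected Sums}

We first bound the number of non-alternating factors. The argument is that of the spanning surface defect (cf.\ \cite{It}, \cite{KPRS}).

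\begin{lemma}\label{count}
A knot $K$ has at most $2g_T(K)$ non-alternating prime factors.
\end{lemma}
\begin{proof}
For spanning surfaces $F$ and $F'$ with boundary slopes $r$ and $r'$, put $\delta=b_1(F)+b_1(F')-\frac12(r-r')$. Up to sign, $\frac12(r-r')$ is the difference of the signatures of their Gordon--Litherland forms \cite{GL}. So $\delta$ is a nonnegative integer. If it vanishes, the forms are definite of opposite signs, and the knot is alternating by Greene's theorem \cite{Gr}.

The all-$A$ and all-$B$ state surfaces of a diagram $D$ have slopes differing by $2c(D)$. Suitably ordered, they have $\delta=2g_T(D)$. Compress both until they meet each decomposing sphere in one arc, discarding closed components. This preserves slopes and does not increase $b_1$. The surfaces then split into spanning surfaces for the factors, and $\delta$ is additive.
\end{proof}

The number of alternating factors cannot be bounded, so we must also control the number of spheres.

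\begin{lemma}\label{few}
Suppose a marked diagram with $e$ marks has a sphere system for $K_1,\dots,K_n$ outside its boxes. Then some marked diagram with $e$ marks and the same boxes, possibly of another knot, has a sphere system for $K_1,\dots,K_n$ that is empty, or is standard with $m=O(e+n)$.
\end{lemma}
\begin{proof}
Among diagrams with $e$ marks and these boxes that admit a system outside the boxes, take one with fewest crossings. We may assume that the empty set is not a system. Let $\Sigma$ be standard.

Smoothing a crossing outside the boxes, in the way that leaves a knot, gives a marked diagram with the same marks. If the crossing lies in a cell, only the knot of the piece containing that cell changes. So clean cells in extra pieces have no crossings.

\emph{Step 1: Every clean cell $p$ has $\iota_\pm(p)\ge0$.} Suppose $\iota_+(p)<0$. As in Lemma \ref{cells}, $p$ is a disk with $\sigma=o=0$ and $u\ne1$. Its boundary is a single top curve, so it has at most two punctures. Counting ends shows that $u$ is at most the number of punctures. Since $\Sigma$ has no unpunctured component, there are exactly two punctures, and $u$ is $0$ or $2$.

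If $u=0$, the top and bottom disks bounded by $\partial p$ enclose a piece with alternating knot. This piece is extra, so $p$ has no crossings and the sphere can be deleted. This contradicts the choice of $\Sigma$.

Let $u=2$. A twice-punctured disk running under $p$ and across its two gates cuts off a summand from the knot of the piece. This summand is alternating by \eqref{hook}, with the punctures of $p$ as upper endpoints. If the piece is $W_i$, the other summand must be $K_i$. Smoothing all crossings of $p$ then makes the first summand trivial and keeps a sphere system. So in every case $p$ has no crossings. Its two strands join under gates to punctures, and each cuts off a disk forbidden by Lemma \ref{taut}(2). The argument for $\iota_-$ is symmetric.

By \eqref{index}, only $O(e)$ cells are not clean or have $\iota_++\iota_->0$.

\emph{Step 2: Every extra piece $W$ with one boundary sphere contains such a cell.} Suppose not. Then each cell in $W$ has no crossings, and has $o=u$. An annular cell without gates would give two boundary spheres, so each cell is a disk with $\sigma+o=2$.

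Follow the strand from a puncture into its cell $p$. Suppose it ends at the other puncture. Then it is all of $K\cap W$, every cell in $W$ has type $(2,0,0)$, and every top and bottom region in $W$ is an annulus. This makes the ball $W$ an $I$-bundle over a closed surface, which is impossible.

So the strand ends at a gate. Since $o=u$, the other puncture is also joined to a gate of $p$. Now $p$ has $o+1$ disjoint strands and $2-o$ plain gates, where $o$ is $1$ or $2$. The strands cut off at least two outermost disks. One of them is cut off by a strand ending at a puncture and has no plain gate. This contradicts Lemma \ref{taut}(2).

\emph{Step 3: Counting.} In the tree dual to $\Sigma$, no two extra vertices are adjacent, since the sphere between them could be deleted. Hence fewer than $n$ extra vertices have degree at least two. By Step 2, only $O(e)$ have degree one.
\end{proof}

\begin{proposition}\label{split}
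Under the hypothesis of Lemma \ref{few}, the knots $K_1,\dots,K_n$ have marked diagrams with $O(e+n)$ marks in total. These have no boxes if the given diagram has none.
\end{proposition}
\begin{proof}
Take $\Sigma$ from Lemma \ref{few}. If it is empty there is nothing to prove. Otherwise apply Proposition \ref{structure}.

By parity, the boundary of a twice-punctured disk in a piece bounds an unpunctured disk in the boundary of the piece. So cutting along the disk, and adding a closing arc on each side, expresses the knot of the piece as the connected sum of the knots of two pieces. Cut the component of $M$ that comes from $W_i$ along all its frontier rectangles in this way. Since $K_i$ is prime, one resulting piece $(W,k)$ has knot $K_i$.

This piece is not a ball of $\A$, because $K_i$ is not alternating. It contains no component of $\B$ that meets $K$. Otherwise, by Proposition \ref{structure}(1), $k$ would be a closed curve parallel into a boundary sphere, and so would be trivial. Hence $k\subset\Theta$, and $\B\cap W$ meets $\partial W$ only in its horizontal boundary. We now find a cycle $J_i\subset\Theta$ of knot type $K_i$. If $k$ is closed, let $J_i=k$.

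Otherwise, remove tubes around the arcs of $k$ from $W$ to obtain a punctured exterior $E$ of $K_i$. The frontier annuli miss the tubes, so Lemma \ref{core} applies. The torus $T'$ is a cyclic union of meridional annuli. Each is a tube, a frontier annulus, or an annulus $Z\subset\partial W$.

A circle in $Z$ that misses $\Theta_0$ lies in a rectangle, in a component of $\B$ in $E'$, or in an unpunctured disk of $\Sigma$. In each case it is inessential in $Z$. So $\Theta_0$ contains an embedded path across $Z$ that meets $\partial Z$ only at its ends. Join these paths across each frontier annulus, using its boundary circles and its chosen fiber. Join them across each tube, using the arc of $k$ inside it. The result is a cycle $J_i\subset\Theta$ isotopic to a longitude of $T'$, so it has type $K_i$.

Each special cell lies entirely inside or entirely outside $W$, and the same is true of each region removed in Lemma \ref{core}. So $J_i$ uses all or none of the strands in that cell. Take the diagram of $J_i$ given by Proposition \ref{structure}(4). Keep the marks and boxes in the cells it uses. Add marks at the gates and punctures of those cells, and on the edges at the new crossings. This is a marked diagram. The $J_i$ are disjoint, so there are $O(e+m)=O(e+n)$ marks in all.
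\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
The Turaev genus of diagrams is additive, which gives the upper bound. By that bound, it suffices to prove the lower bound for the prime factors of a knot $K$. Let $g=g_T(K)$ and apply Proposition \ref{reduce}. The first two lists contribute $O(g)$. Let $K_1,\dots,K_n$ now denote the non-alternating prime factors of $K_0$. By Lemma \ref{count}, $n\le2g$.

Take any sphere system $\Sigma$ for these factors, and let $S$ be the union of the box spheres. Each curve of $S\cap\Sigma$ bounds a disk in $\Sigma$ with at most one puncture. By parity and the incompressibility of $S$, no such curve divides the punctures of a box sphere into two pairs. So each bounds a disk in $S$ with at most one puncture. Surgeries (S0) and (S1) along innermost disks make $\Sigma$ disjoint from $S$. Long chains have no local knots, so spheres inside boxes can be deleted.

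Proposition \ref{split} and Lemma \ref{upper} now give $\sum g_T(K_i)=O(g)$.
\end{proof}

\subsection{Satellites}

\begin{proposition}\label{tori}
Let $X_1,\dots,X_n\subset S^3-K$ be disjoint tight exteriors of prime knots $C_1,\dots,C_n$. There are knots $J_i$, each equal to $C_i$ or to a cable of $C_i$, with $\sum c(J_i)=O(g_T(K))$.
\end{proposition}
\begin{proof}
Let $\Sigma=\bigcup\partial X_i$.

\emph{Step 1: Reduction to prime $K$.} Take spheres cutting $K$ into its prime factors. If $\Sigma$ meets one of them, some innermost disk on that sphere has at most one puncture. By (S0) and (S1), we can therefore isotope $\Sigma$ off the spheres. Each $X_i$ then lies in one piece. It is tight for the knot of that piece, since a meridian disk can be moved off the trivial ball pairs that cap the piece. By Theorem \ref{sum} we may treat the factors separately, so assume $K$ is prime.

A prime knot with $g_T\le1$ is not a satellite (cf.\ \cite{Me}, \cite{Ad}, \cite{Lo2}). So $K=K_0$ in Proposition \ref{reduce}. Fix the marked diagram given there, which has $e=O(g_T(K))$ marks.

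\emph{Step 2: Moving $\Sigma$ out of the boxes.} Isotope $\Sigma$ to meet the union $S$ of the box spheres minimally. By (S0) and (S1), each curve of intersection divides the punctures of a box sphere into two pairs. It is essential on $\Sigma$, since $S$ is incompressible.

Suppose there are such curves. One of them bounds a twice-punctured disk in $S$ whose interior misses $\Sigma$, so it is a meridian of some $C_i$. On its other side is an annulus of $S$ in $X_i$. This annulus is boundary parallel because $C_i$ is prime, and an isotopy across it reduces $S\cap\Sigma$. Hence $S\cap\Sigma=\emptyset$.

Suppose $X_i$ lies inside a box with chain $t$. Choose an integral tangle $\rho$ so that $K^*=\num(t+\frac13+\frac13+\rho)$ is a knot. Both sides of the box sphere are prime tangles. So $K^*$ is prime, and the box sphere is incompressible in its complement. It follows that $\partial X_i$ is incompressible there too. It is not boundary parallel, because a product of a torus and an interval contains no incompressible four-holed sphere. Thus $K^*$ is a prime satellite with $g_T\le1$, a contradiction.

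\emph{Step 3: Finding the cables.} Make $\Sigma$ standard and apply Proposition \ref{structure} with $m=0$. Let $E$ be the component of $M$ that comes from $X_i$. It misses $K$, so $\B\cap E$ meets $\partial E$ only in its horizontal boundary. If some frontier annulus in $E$ has an essential non-meridional boundary curve, let $J_i$ be that curve.

Otherwise apply Lemma \ref{core}. A circle on $T'$ that misses $\Theta_0$ lies in a component of $\B$ in $E'$, in a frontier annulus minus a fiber, or in a disk of $\Sigma$. So it is null-homotopic. Thus $\Theta_0\cap T'$ meets every meridian. It therefore contains an embedded cycle $J_i$ that is essential and non-meridional on $T'$.

In both cases $J_i$ is $C_i$ or a cable of $C_i$. The $J_i$ are disjoint cycles in $\Theta_0$, so $\sum c(J_i)=O(e)$ by Proposition \ref{structure}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sat}]
Write $C=C_1\#\cdots\#C_n$ with each $C_i$ prime. The complement of the given solid torus contains disjoint exteriors $X_i$ of the $C_i$, and $C$ has wrapping number one in each $\overline{S^3-X_i}$. Wrapping numbers multiply for nested solid tori \cite{Sc}, so the $X_i$ are tight. Take $J_i$ from Proposition \ref{tori}. Lackenby's theorem \cite[Theorem 1.1]{La2} gives $c(C_i)\le10^{13}c(J_i)$. Hence
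\[c(C)\le\sum c(C_i)\le10^{13}\sum c(J_i)=O(g_T(K)).\qedhere\]
\end{proof}

The hypothesis on the wrapping number is necessary, since a connected sum of alternating knots has Turaev genus zero. The order of growth is best possible. If $P$ is a fixed pattern of wrapping number at least two, the usual diagram of the satellite $P(C)$ has at most $N_P\,c(C)$ crossings, for a constant $N_P$. So for every nontrivial knot $C$,
$$c(C)/N\le g_T(P(C))\le N_P\,c(C).$$

For example, the Turaev genus of the untwisted Whitehead double of any nontrivial knot is comparable to the crossing number of that knot. The bound of \cite{Lo} cannot detect this. Twist knots have genus one and knot Floer homology in a bounded range of gradings. By Hedden's formula \cite{He}, their untwisted doubles have bounded knot Floer width.

\section{The Dealternating Number}\label{daltsec}

The dealternating number $\dalt(K)$ is the least number of crossing changes that turn some diagram of $K$ into an alternating diagram. It is subadditive under connected sum \cite{Lo2} and satisfies $g_T\le\dalt$ \cite{AK}. So Theorem \ref{sat} holds for $\dalt$ at once. Theorem \ref{sum} needs a short additional argument.

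\begin{theorem}
There is a universal constant $N$ such that, for all $n$ and all knots $K_1,\dots,K_n$,
$$\dalt(K_1\#\cdots\#K_n)\ge\frac1N\sum_{i=1}^n\dalt(K_i).$$
\end{theorem}
\begin{proof}
We first show that a knot having a diagram $D$ with $e$ non-alternating edges has $\dalt\le e$. Each face has an even number of such edges. So there is a union $U$ of disjoint circles that crosses each of them once and meets $D$ nowhere else. In a checkerboard coloring of $D\cup U$, all crossings of $D$ have the same sign. Thus the $e$ new crossings can be chosen to make $D\cup U$ alternating.

Smooth one crossing on each circle of $U$. The diagram is still alternating. Changing at most $e$ crossings lifts $U$ above $D$, and gives a diagram of the original knot summed with unknots. This proves the claim.

Now let $K$ be the connected sum and put $d=\dalt(K)$. By subadditivity, it suffices to bound the sum over the non-alternating prime factors of $K$. By Lemma \ref{count} there are at most $2d$ of them. The knot $K$ has a marked diagram with no boxes and at most $4d$ marks. By Proposition \ref{split}, these factors have diagrams with $O(d)$ non-alternating edges in total, and the claim finishes the proof.
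\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} T. Abe, \emph{The Turaev genus of an adequate knot}, Topology Appl. 156 (2009).

\bibitem{AK} T. Abe and K. Kishimoto, \emph{The dealternating number and the alternation number of a closed 3-braid}, J. Knot Theory Ramifications 19 (2010).

\bibitem{Ad} C. Adams, \emph{Toroidally alternating knots and links}, Topology 33 (1994).

\bibitem{AL} C. Armond and A. Lowrance, \emph{Turaev genus and alternating decompositions}, Algebr. Geom. Topol. 17 (2017).

\bibitem{CK} A. Champanerkar and I. Kofman, \emph{A survey on the Turaev genus of knots}, Acta Math. Vietnam. 39 (2014).

\bibitem{CKS} A. Champanerkar, I. Kofman and N. Stoltzfus, \emph{Graphs on surfaces and Khovanov homology}, Algebr. Geom. Topol. 7 (2007).

\bibitem{DFKLS} O. Dasbach, D. Futer, E. Kalfagianni, X.-S. Lin and N. Stoltzfus, \emph{The Jones polynomial and graphs on surfaces}, J. Combin. Theory Ser. B 98 (2008).

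\bibitem{DL} O. Dasbach and A. Lowrance, \emph{Turaev genus, knot signature, and the knot homology concordance invariants}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{GL} C. McA. Gordon and R. Litherland, \emph{On the signature of a link}, Invent. Math. 47 (1978).

\bibitem{Gr} J. Greene, \emph{Alternating links and definite surfaces}, Duke Math. J. 166 (2017).

\bibitem{He} M. Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. 11 (2007).

\bibitem{It} T. Ito, \emph{A characterization of almost alternating knots}, J. Knot Theory Ramifications 27 (2018).

\bibitem{JKK} H. Jung, S. Kang and S. Kim, \emph{Concordance invariants and the Turaev genus}, arXiv:2010.00031.

\bibitem{Ke} S. Ketchell, \emph{The crossing number and arc index of satellite knots}, arXiv:2609.20900.

\bibitem{Ki} S. Kim, \emph{Link diagrams with low Turaev genus}, Proc. Amer. Math. Soc. 146 (2018).

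\bibitem{KK} S. Kim and I. Kofman, \emph{Turaev surfaces}, arXiv:1901.09995.

\bibitem{KPRS} J. Knihs, J. Patel, T. Rugg and J. Sabloff, \emph{A refinement of the spanning surface defect in 3 and 4 dimensions}, arXiv:2602.13186.

\bibitem{La1} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. 2 (2009).

\bibitem{La2} M. Lackenby, \emph{The crossing number of satellite knots}, Algebr. Geom. Topol. 14 (2014).

\bibitem{Li} W. B. R. Lickorish, \emph{Prime knots and tangles}, Trans. Amer. Math. Soc. 267 (1981).

\bibitem{Lo} A. Lowrance, \emph{On knot Floer width and Turaev genus}, Algebr. Geom. Topol. 8 (2008).

\bibitem{Lo2} A. Lowrance, \emph{Alternating distances of knots and links}, Topology Appl. 182 (2015).

\bibitem{Me} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).

\bibitem{Sc} H. Schubert, \emph{Knoten und Vollringe}, Acta Math. 90 (1953).

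\bibitem{Th} M. Thistlethwaite, \emph{An upper bound for the breadth of the Jones polynomial}, Math. Proc. Cambridge Philos. Soc. 103 (1988).

\bibitem{Tu} V. Turaev, \emph{A simple proof of the Murasugi and Kauffman theorems on alternating links}, Enseign. Math. 33 (1987).

\end{thebibliography}

\end{document}
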